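\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The Hunt--Ott conjecture for smooth potentials]{The Hunt--Ott conjecture for smooth potentials over typical hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

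\begin{abstract}
Hunt and Ott conjectured that, for a typical chaotic system, the time averages of a typical smooth function are maximized at a periodic orbit. We prove this for Axiom~A diffeomorphisms in every dimension and every class $C^r$, $2\le r\le\infty$. For a residual and prevalent set of diffeomorphisms, and for each of their locally maximal hyperbolic sets, the $C^r$ functions with a unique, periodic and stable maximizing measure form an open, dense and prevalent set. For every $C^2$ Axiom~A diffeomorphism and finite $r\ge2$, we show that the maximizing measure of a prevalent $C^r$ function is carried by a linearly recurrent set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A statement about almost every smooth function needs a substitute for Lebesgue measure. The usual one is due to Hunt, Sauer, and Yorke \cite{HSY92}. A subset of a completely metrizable vector space is \emph{shy} if it lies in a Borel set all of whose translates are null for some compactly supported probability measure. The complement of a shy set is \emph{prevalent}, and prevalent sets are dense.

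To apply this notion to diffeomorphisms of a closed smooth manifold $M$, embed $M$ in $\R^D$ and let $\Pi$ be the nearest-point retraction of a thin tubular neighborhood onto $M$. We call $\cG\subseteq\Diff^s(M)$ \emph{prevalent} if the maps $G$ with $\Pi\circ G\in\Diff^s(M)\setminus\cG$ form a shy subset of $C^s(M,\R^D)$.

Let $\Lambda$ be a nonempty compact locally maximal hyperbolic set of a diffeomorphism $T$. For a continuous potential $f$, write $\nu(f)=\int f\,\mathrm d\nu$ and
\[
\beta(f)=\max\{\nu(f):\nu\text{ is a $T$-invariant probability measure on }\Lambda\}.
\]
A measure attaining the maximum is \emph{maximizing}. We say that $f\in C^1(M)$ is \emph{locked} if the invariant probability measure on one periodic orbit is the unique maximizing measure of every function $C^1$-close to $f$. If $T$ satisfies Axiom~A, its nonwandering set $\Omega(T)$ is a locally maximal hyperbolic set carrying all invariant measures, and we take $\Lambda=\Omega(T)$.

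On the basis of numerical experiments, Hunt and Ott \cite{HO96a,HO96b} conjectured that a typical smooth potential over a typical chaotic system has a periodic maximizing measure. Our main result confirms this for uniformly hyperbolic diffeomorphisms.

\begin{theorem}[Main Theorem]\label{t:main}
Let $M$ be a closed manifold of any dimension and $2\le s\le\infty$. There is a residual and prevalent set $\cG^s\subseteq\Diff^s(M)$ with the following property. For each $T\in\cG^s$, each locally maximal hyperbolic set $\Lambda$ of $T$, and each $2\le r\le\infty$, the locked potentials form an open, dense and prevalent subset of $C^r(M)$.
\end{theorem}

Let $\mathcal A^s\subseteq\Diff^s(M)$ be the open set of Axiom~A diffeomorphisms without cycles. It contains all Anosov diffeomorphisms.

\begin{cor}\label{c:joint}
For $2\le r,s\le\infty$, the pairs $(T,f)$ with $f$ locked form an open and dense subset of $\mathcal A^s\times C^r(M)$.
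\end{cor}

Yuan and Hunt \cite{YH99} stated a topological form of the conjecture. For Lipschitz potentials it was proved by Contreras \cite{Co16} over expanding maps. Huang, Lian, Ma, Xu, and Zhang \cite{HLMXZ} treated H\"older, Lipschitz and $C^1$ potentials over Axiom~A diffeomorphisms, and Hao, Huang, Jenkinson, and Li \cite{HHJL} proved Corollary~\ref{c:joint} in those classes. These proofs perturb $f$ by a function comparable to the distance to a periodic orbit, which cannot be done in $C^2$.

Prevalence was first obtained on the full shift, for potentials with super-exponentially decaying variations, by Bochi and Zhang \cite{BZ16} and by Ding, Li, and Zhang \cite{DLZ24}. Hao, Koval, and Li \cite{HKL} recently reached Lipschitz potentials on subshifts of finite type. For potentials of class $C^2$ or higher, the closest work we know is that of Gao, Shen, and Zhang \cite{GSZ}. They treat analytic expanding circle maps and, by approximation, generic smooth ones. Their proof uses one-dimensional arguments at two essential points.

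We also obtain a result for every diffeomorphism. Let $K$ be an infinite uniquely ergodic hyperbolic set, and let $-\chi_-<0<\chi_+$ be its two Lyapunov exponents closest to zero on either side. Distinct points $x,y\in K$ form a \emph{strong stable pair} if
\[
\limsup_{t\to+\infty}\frac1t\log d(T^tx,T^ty)<-\chi_-.
\]
\emph{Strong unstable pairs} are defined in the same way from $T^{-1}$ and $\chi_+$. We call $K$ \emph{degenerate} if $\chi_-=\chi_+$ or if $K$ contains a pair of either kind.

\begin{theorem}\label{t:every}
Let $\Lambda$ be a locally maximal hyperbolic set of any $T\in\Diff^2(M)$, and let $2\le r<\infty$. A prevalent $f\in C^r(M)$ has a unique maximizing measure $\mu$. Moreover, either $f$ is locked, or $\supp\mu$ is degenerate and conjugate to an infinite linearly recurrent subshift.
\end{theorem}

In particular, typical maximizing measures have at most linear complexity, in line with the prediction in \cite{Boc18}. We do not rule out the second alternative for the exceptional diffeomorphisms, so we do not prove the Yuan--Hunt conjecture for \emph{every} $T$. Note that $\chi_-=\chi_+$ always holds for symplectic maps.

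\smallskip
\textbf{Main ideas of the proof.} Suppose that a random potential has a non-periodic maximizing measure $\mu$. Convexity of $\beta$ forces nearly maximizing measures to be close to $\mu$. As a result, $\supp\mu$ is a subshift that we call \emph{rigid}: all cycles in its Rauzy graph of order $\kappa n$ contain the words of length $n+1$ with exactly the same frequencies. Such subshifts exist, so this is not yet a contradiction.

We prove two combinatorial facts about rigid subshifts. First, they are linearly recurrent. Hence there are so few of them that a typical $T$ is non-degenerate on all of them at once. Second, they contain arbitrarily long \emph{rings}, that is, cyclic patterns of pasts and futures attached to a common word. A ring defines a linear functional on potentials. Maximality makes its value at $f$ very small. Non-degeneracy makes its norm much larger than that value, and this is almost surely impossible for a random $f$.

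Several ingredients come from earlier work. Hilbert bricks and the graph formulation are from \cite{BZ16,DLZ24}. Convexity was used for prevalent uniqueness in \cite{Mo21}, and periodic approximation for zero entropy in \cite{Mo08,HKL}. Cutting a cycle in two is a key step in \cite{HLMXZ}. Rigidity is related to the uniform concentration principle of \cite{HKL}. The absence of strong pairs is the hypothesis studied in \cite{BC16}.

\smallskip
Section~\ref{s:prelim} collects background. Section~\ref{s:concrete} reduces the results above to Theorems~\ref{t:brick} and~\ref{t:diffeo}. Section~\ref{s:graphs} contains the combinatorics, and Section~\ref{s:diffeo} proves Theorem~\ref{t:diffeo}. Sections~\ref{s:random} and~\ref{s:proof} prove Theorem~\ref{t:brick}.

\section{Preliminaries}\label{s:prelim}

The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on times or on lengths of words.

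\subsection{Subshifts}
Let $\A$ be a finite alphabet and $\sigma$ the shift on $\A^\Z$, which carries a standard metric. For a minimal subshift $X$, let $\cL_n=\cL_n(X)$ be the set of words of length $n$ that occur in $X$. We call such words \emph{legal}. We write $\nu[w]$ for the mass of the cylinder of a word $w$. The subshift is \emph{linearly recurrent} if, for some $L$ and all $n$, each legal word of length $Ln$ contains every word of $\cL_n$.

The \emph{Rauzy graph} $\Gamma_n$ has vertex set $\cL_n$ and arc set $\cL_{n+1}$, each arc leading from its prefix to its suffix. It is a strongly connected subgraph of the de~Bruijn--Good digraph. Its bi-infinite paths form a subshift of finite type $X_n\supseteq X$. A \emph{cycle} is a closed directed path, possibly with repeated vertices. Taking suffixes projects $\Gamma_{n'}$ onto $\Gamma_n$ for $n'\ge n$.

Suppose that $x,y\in X_N$ agree on an interval $I$ with at least $N$ elements. Their \emph{splice} $[x,y]\in X_N$ along $I$ equals $x$ on $I$ and to its left, and equals $y$ on $I$ and to its right.

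\subsection{Hyperbolic sets}
We use the standard theory of hyperbolic sets \cite{KH95} and the following two results for a locally maximal hyperbolic set $\Lambda$.

\smallskip
\emph{Sub-actions} \cite[Theorem~1.3]{STY}. For each Lipschitz $f$ there is a Lipschitz $u$ such that
\begin{equation}\label{e:F}
F\coloneqq\beta(f)-f+u\circ T-u\ge0\quad\text{on }\Lambda.
\end{equation}

\emph{Periodic approximation} (\cite{BQ07}; see \cite[Theorem~7.3]{BG19}). Let $K\subseteq\Lambda$ be nonempty, compact and invariant, and let $k\in\N$. For every small $\ve>0$, the $\ve$-neighborhood of $K$ in $\Lambda$ contains a periodic orbit of period at most $\ve^{-1/k}$.

\smallskip
A \emph{coding} consists of a subshift of finite type $\Sigma\subseteq\A^\Z$, an open set $\cO\subseteq\Diff^2(M)$, and open sets $U_a$, $a\in\A$, whose closures are disjoint and lie in coordinate charts. We require that for $T\in\cO$ each $x\in\Sigma$ be the itinerary of exactly one point $\pi_T(x)$, and that $\pi_T$ be a conjugacy onto a hyperbolic set. The map $\pi_T$ is then bi-H\"older, locally uniformly in $T$, and $T\mapsto\pi_T\in C^0(\Sigma,M)$ is $C^1$. When $T$ is fixed we write $\pi=\pi_T$ and
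\[
x(t)=T^t\pi(x),
\]
and we regard $x(t)$ as a vector in the chart of $U_{x_t}$.

Every totally disconnected compact hyperbolic set $K$ has the form $\pi(X)$ for a subshift $X\subseteq\Sigma$ of some coding. To see this, cover $K$ by small open sets with disjoint closures. Let $\Sigma$ consist of the sequences whose subwords of some large length occur as itineraries in $K$, and apply the shadowing lemma and expansiveness. We may choose the $U_a$ among finite unions of basic open sets, and $\cO$ from a countable base. So \emph{countably many codings suffice}, and we use only these. If $K\subseteq\Lambda$, local maximality gives $\pi(X_N)\subseteq\Lambda$ for large $N$.

Since $\pi^{-1}$ is H\"older, mollification gives the following.

\begin{lemma}\label{l:bump}
Let $I\ni0$ be an interval of integers. The indicator of a cylinder on $I$, viewed as a function on $\pi(\Sigma)$, has a smooth extension to $M$ of $C^R$ norm at most $e^{C_R|I|}$.
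\end{lemma}

\subsection{Locking}
For each periodic orbit $O\subseteq\Lambda$, let $\mu_O$ be its invariant probability measure. Fix a smooth $\psi_O\colon M\to[0,1]$ that vanishes exactly on $O$. The next lemma is classical; compare \cite{YH99,CLT01}.

\begin{lemma}\label{l:lock}
Suppose that $\mu_O$ maximizes $f+t\psi_O$ for some $t>0$, and let $0<\theta\le1$. Then $\mu_O$ is the unique maximizing measure of $f+g$ whenever $\|g\|_{C^\theta(\Lambda)}$ is small enough. In particular, $f$ is locked.
\end{lemma}

\begin{proof}
Let $U$ be a small neighborhood of $O$. An orbit segment that stays in $U$ is exponentially close to $O$ away from its ends. So its sum of $g-\mu_O(g)$ is at most $C\|g\|_{C^\theta}$. The ergodic theorem gives, for every invariant $\nu$,
\[
\nu(g)-\mu_O(g)\le C\|g\|_{C^\theta}\,\nu(\Lambda\setminus U)\le C\|g\|_{C^\theta}\,\nu(\psi_O).
\]
By hypothesis $\nu(f)\le\mu_O(f)-t\nu(\psi_O)$. Adding the two inequalities proves the lemma, since $\nu(\psi_O)>0$ for $\nu\ne\mu_O$.
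\end{proof}

\section{A concrete formulation of Theorem~\ref{t:main}}\label{s:concrete}

\begin{definition}
Let $\kappa\ge2$ be an integer. An infinite minimal subshift $X$ is \emph{$\kappa$-rigid} if, for every $n\ge1$, all invariant probability measures on $X_{\kappa n}$ assign the same masses to the words of length $n+1$. A \emph{rigid set} of $T$ is a set $\pi_T(X)$, where $X$ is $\kappa$-rigid for some $\kappa$ and is contained in the subshift $\Sigma$ of a coding.
\end{definition}

A rigid subshift is uniquely ergodic. We show in Proposition~\ref{p:LR} that it is linearly recurrent.

We now construct the random potential. Fix $T$, $\Lambda$, and a finite $r\ge2$. Assume that $M\subseteq(0,1)^D$. Let $(g_j)$ list the functions $\psi_O$ together with the restrictions to $M$ of $\cos(2\pi k\cdot x)$ and $\sin(2\pi k\cdot x)$, $k\in\Z^D$. Choose weights $a_j\in(0,1]$ with
\[
\sum_ja_j<\infty,\qquad\sum_ja_j\|g_j\|_{C^r}\le2^{-r},
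\]
the weights of frequency $k$ being a constant multiple of $(1+|k|)^{-r-D-1}$. Put $R=2r+3D+3$. For a bounded linear functional $\Xi$ on $C^1(M)$, let $\|\Xi\|_R=\sup\{\Xi(g):\|g\|_{C^R}\le1\}$. Extending $g$ periodically and expanding it in a Fourier series gives
\begin{equation}\label{e:fourier}
\|\Xi\|_R\le C\sup_ja_j^2|\Xi(g_j)|.
\end{equation}
Let $\P_r$ be the law of $\sum_j\omega_ja_jg_j$, where the $\omega_j$ are independent and uniform on $[-1,1]$. Its support is a compact subset of $C^r(M)$.

\begin{theorem}\label{t:brick}
Let $\Lambda$ be a locally maximal hyperbolic set of $T\in\Diff^2(M)$, and let $f_0\in C^2(M)$. For $\P_r$-almost every $g$, the potential $f=f_0+g$ has a unique maximizing measure $\mu$, and either $f$ is locked or $\supp\mu$ is a degenerate rigid set.
\end{theorem}

\begin{theorem}\label{t:diffeo}
For $2\le s\le\infty$, the set $\cG^s$ of diffeomorphisms with no degenerate rigid set is residual and prevalent in $\Diff^s(M)$.
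\end{theorem}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:every} assuming Theorems~\ref{t:brick} and~\ref{t:diffeo}]
The almost sure conditions used to prove Theorem~\ref{t:brick} are Borel conditions on $f$ that do not involve $f_0$. So Theorem~\ref{t:every} follows from Theorem~\ref{t:brick} and Proposition~\ref{p:LR}.

Let $T\in\cG^s$, and let $E\subseteq C^2(M)$ be the closed set of potentials that are not locked. Theorem~\ref{t:brick} gives
\begin{equation}\label{e:transverse}
\P_r(f_0+g\in E)=0\qquad\text{for all }f_0\in C^2(M),\ 2\le r<\infty.
\end{equation}
This proves Theorem~\ref{t:main} for finite $r$.

For $r=\infty$ we combine the measures $\P_k$, $k\ge3$. Let $g^{k,J}$ be the sum of the first $J$ terms of the series defining $\P_k$. We claim that $\P(f_0+g^{k,J}\in E)\to0$ as $J\to\infty$, uniformly over $\|f_0\|_{C^3}\le k$. If not, this probability stays above some $\eta>0$ along sequences $J_i\to\infty$ and $f_i$, where we may assume that $f_i\to f_0$ in $C^2$. With probability at least $\eta$, infinitely many of these events occur. Since $E$ is closed, this contradicts \eqref{e:transverse}.

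Choose $J_k$ so that the probability is at most $1/k$, and let $g=\sum_{k\ge3}g^{k,J_k}$ with independent summands. Each summand is smooth, and the $k$th has $C^k$ norm at most $2^{-k}$. Hence the law of $g$ has compact support in $C^\infty(M)$. Given $f_0\in C^\infty(M)$, condition on all summands except the $k$th. This shows that $\P(f_0+g\in E)\le1/k$ for all $k\ge\|f_0\|_{C^3}+1$, so the probability is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:joint}]
Density follows from Theorem~\ref{t:main}. Suppose that $f$ is locked on $O$ for $T\in\mathcal A^s$. Then $\mu_O$ maximizes $f+t\psi_O$ for small $t>0$. By $\Omega$-stability, for $T'$ near $T$ there is a conjugacy $h\colon\Omega(T)\to\Omega(T')$. These conjugacies are uniformly H\"older and tend to the inclusion as $T'\to T$. By interpolation, $f'\circ h\to f$ in $C^\theta(\Omega(T))$ as $(T',f')\to(T,f)$, for some $\theta>0$. Lemma~\ref{l:lock} now gives openness.
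\end{proof}

\section{Rauzy graphs of rigid subshifts}\label{s:graphs}

In this section $X$ is $\kappa$-rigid, $\mu$ is its invariant measure, and $\gamma(n)$ is the length of the shortest cycle in $\Gamma_n$. Clearly $\gamma(n)\le|\cL_n|$.

\subsection{Linear recurrence}
Two occurrences of a word $w$ in a point of $X$ are at least $\gamma(|w|)$ apart, so $\mu[w]\le1/\gamma(|w|)$. By rigidity, every cycle in $\Gamma_{\kappa n}$ contains each $w\in\cL_{n+1}$ with frequency exactly $\mu[w]>0$. Therefore
\begin{equation}\label{e:basic}
|\cL_{n+1}|\le\gamma(\kappa n),\qquad\frac1{\gamma(\kappa n)}\le\mu[w]\le\frac1{\gamma(n)}\quad\text{for }w\in\cL_n.
\end{equation}
Since $X$ is infinite, $|\cL_n|>n$, and the first inequality gives $\gamma(n)\ge n/\kappa$.

The graph $\Gamma_n$ has a vertex with two outgoing arcs. A cycle using every arc visits this vertex twice, so it splits into two cycles. Thus, for $n'\ge n$,
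\begin{equation}\label{e:double}
\text{a cycle in $\Gamma_{n'}$ containing all of $\cL_{n+1}$ has length at least $2\gamma(n)$.}
\end{equation}
In particular, $\gamma(\kappa n)\ge2\gamma(n)$.

\begin{prop}\label{p:LR}
There is $L=L(\kappa)$ such that, for all $n$, we have $\gamma(n)\le|\cL_n|\le Ln$, and each legal word of length $Ln$ contains every word of $\cL_n$.
\end{prop}

\begin{proof}
By \eqref{e:basic}, a word of $\cL_n$ has mass at least $1/\gamma(\kappa n)\ge2/\gamma(\kappa^2n)$. So it has at least two legal right extensions of length $\kappa^2n$. Apply this with $\kappa n$ in place of $n$. From each vertex of $\Gamma_{\kappa n}$ there start at least $2^i$ paths of each length $j\ge i\kappa^3n$.

\smallskip
\emph{Claim.} Distinct paths in $\Gamma_{\kappa n}$ with the same initial vertex and lengths $j_1,j_2<\gamma(n)/2$ have distinct terminal vertices.

\smallskip
Suppose that two such paths end at the same vertex. Close both with the same return path and project to $\Gamma_n$. By rigidity, the numbers of times the two projected paths use an arc $w$ differ by $(j_1-j_2)\mu[w]$. Since $j_1+j_2<|\cL_{n+1}|$, some arc is used by neither, so $j_1=j_2$. The projections therefore have the same initial vertex and use the same arcs. They are shorter than $\gamma(n)$, so they repeat no vertex, and hence they coincide. The projection records the appended letters, so the original paths coincide as well. This proves the claim.

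Put $q(n)=\gamma(n)/n$, and suppose that $q(n)$ is large in terms of $\kappa$. Then there is an integer $i\ge q(n)/(4\kappa^3)$ with $(i+1)\kappa^3n<\gamma(n)/2$. Counting the paths of lengths in $[i\kappa^3n,(i+1)\kappa^3n)$ gives
\[
\kappa^3n\,2^i\le|\cL_{\kappa n}|\le\gamma(\kappa^2n),\qquad\text{so}\qquad q(\kappa^2n)\ge2^{q(n)/(4\kappa^3)}.
\]
If $q(n)$ exceeds a constant depending only on $\kappa$, iteration makes $q(\kappa^{2j}n)$ grow like a tower of exponentials in $j$. This contradicts $q(n')\le|\A|^{n'}$. So $q$ is bounded, and \eqref{e:basic} bounds $|\cL_n|/n$.

Finally, a legal word of length $|\cL_{\kappa n}|+\kappa n$ repeats a vertex of $\Gamma_{\kappa n}$. It therefore contains a cycle, and hence every word of $\cL_n$.
\end{proof}

\begin{lemma}\label{l:count}
Fix $\A$ and $\kappa$. Only $e^{o(n)}$ words of length $n$ occur in some $\kappa$-rigid subshift, and only $e^{o(n)}$ sets arise as $\cL_n(X)$ with $X$ $\kappa$-rigid.
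\end{lemma}

\begin{proof}
Let $\ell=\lceil n^{1/3}\rceil$. Since $|\cL_\ell|\le L\ell$, there are $e^{O(\ell^2)}$ possibilities for $\cL_\ell$. Given $\cL_\ell$, there are at most $(L\ell)^{\lceil n/\ell\rceil}$ legal words of length $n$. This proves the first assertion. The second follows because one legal word of length $Ln$ determines $\cL_n$.
\end{proof}

\subsection{Rings}
\begin{definition}
An \emph{$(n,m,Q)$-ring of size $k\ge2$} consists of a word $w$ of length $n$ and words $p_i,q_i$ of length $Qm$, indexed by $i\in\Z/k\Z$, such that:
\begin{itemize}
\item all the words $p_iwq_i$ and $p_{i+1}wq_i$ are legal;
\item the suffixes of length $m$ of the $p_i$ are pairwise distinct;
\item the prefixes of length $m$ of the $q_i$ are pairwise distinct.
\end{itemize}
\end{definition}

For large $Q$, the pasts and futures separate close to $w$, but the whole pattern remains legal much farther out.

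\begin{prop}\label{p:ring}
There is $b=b(\kappa)$ with the following property. For each integer $Q\ge2$ there is $\delta>0$ such that $X$ has $(n,m,Q)$-rings of size at most $b$ with $\delta n\le m\le n/Q$ and $n$ arbitrarily large.
\end{prop}

\begin{proof}
There are infinitely many $n'$ with $\gamma(n')<2\gamma(\lfloor2n'/3\rfloor)$, since otherwise $\gamma$ would grow superlinearly. For such an $n'$, let $\nu$ be the periodic measure of a shortest cycle in $\Gamma_{n'}$, and put $\Delta=\nu-\mu$. Let $v$ be a shortest word with $\Delta[v]\ne0$, and index it by $[0,h]$. By \eqref{e:double} we have $h\le2n'/3$, and by rigidity $h\ge\lfloor n'/\kappa\rfloor$. Every word of length at most $n'+1$ with nonzero $\Delta$-mass is legal.

Let $E$ be the set of legal words indexed by $[-h,2h]$ that agree with $v$ on $[h/3,2h/3]$. By \eqref{e:basic} and Proposition~\ref{p:LR}, each of them has $\mu$-mass at least $c/h$, while their common part has mass at most $C/h$. So $|E|\le b(\kappa)$.

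For each pair of words in $E$, consider the last index $i_-<h/3$ and the first index $i_+>2h/3$ at which they differ, when these exist. Record the numbers $|i_-|$ and $|i_+-h|$. At most $b^2$ numbers are recorded. Hence, among the $b^2+1$ integers
\[
j=(3Q)^i\Bigl\lfloor\frac{h}{6Q(3Q)^{b^2}}\Bigr\rfloor,\qquad0\le i\le b^2,
\]
there is one for which $(j,3Qj]$ contains no recorded number. Fix this $j$. Let $w$ be the restriction of $v$ to $[j+1,h-j-1]$, and put $m=2j+1$ and $n=|w|=h-m$. Then $\delta n\le m\le n/Q$ for some $\delta=\delta(\kappa,Q)>0$.

Form a bipartite graph whose left vertices are the words $p$ indexed by $[-j,j]$ and whose right vertices are the words $q$ indexed by $[h-j,h+j]$. Join $p$ to $q$ if $\Delta[pwq]\ne0$, and give the edge this weight. There is at least one edge, because $\Delta[v]\ne0$. The words $pw$ and $wq$ have length $h$, so the weights at each vertex sum to zero. Thus no vertex has degree one, and the graph contains a simple cycle.

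Each edge $pwq$ is legal, because $h+m\le n'+1$. It therefore extends to a word of $E$, and the cycle has at most $b$ edges. By the choice of $j$, the restriction of the extension to $[-3Qj,j]$ depends only on $p$, and its restriction to $[h-j,h+3Qj]$ depends only on $q$. These intervals have length at least $Qm$. Extending the vertices of the cycle accordingly produces a ring.
\end{proof}

\section{Perturbations of the diffeomorphism}\label{s:diffeo}

Let $K=\pi(X)$ be a rigid set of $T$, with invariant measure $\mu$. Let $A(x)$ be the matrix of $DT$ at $\pi(x)$ in our charts. It is a H\"older cocycle.

\subsection{Uniform rates}
The following argument adapts Lenz's uniform ergodic theorem \cite{Le02} to H\"older cocycles.

\begin{lemma}\label{l:dom}
There is a dominated splitting
\[
T_KM=E^{ss}\oplus E^{ws}\oplus E^{wu}\oplus E^{uu},
\]
in which the outer bundles may be trivial. All vectors in $E^{ws}$ have uniform exponential rate $-\chi_-$, and all vectors in $E^{wu}$ have uniform rate $\chi_+$.
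\end{lemma}

\begin{proof}
Fix $j$. Put $\phi_n=\log\|\wedge^jA^n\|$ and $\lambda=\inf_n\mu(\phi_n)/n$. Unique ergodicity gives $\phi_n\le(\lambda+\ve)n+C_\ve$ for every $\ve>0$ \cite{Fu97}.

Suppose that $\phi_n(x)\le(\lambda-\eta)n$ for some $x\in X$, with $\eta>0$ fixed and $n$ arbitrarily large. By H\"older continuity there is an integer $H$, independent of $n$, such that $\phi_n\le(\lambda-\eta)n+1$ on the cylinder of $x$ on $[-Hn,Hn]$. By linear recurrence every orbit visits this cylinder within time $(H'-1)n$, for a constant $H'$. Subadditivity then gives
\[
\phi_{H'n}\le(\lambda+\ve)H'n-\eta n+2C_\ve+1
\]
on all of $X$. For $\ve<\eta/(2H')$ and large $n$ this contradicts the definition of $\lambda$.

So $\phi_n/n$ converges uniformly, and every singular value of $A^n$ has a uniform exponential rate. By \cite[Theorem~A]{BG09}, a uniform exponential gap between consecutive singular values gives a dominated splitting. The lemma follows.
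\end{proof}

\subsection{Chords}
Let $Z_N$ be the set of pairs $(x,y)\in X_N\times X_N$ with $x_i=y_i$ for all $i\ge-N$. These compact, forward invariant sets decrease to the diagonal of $X$. For large $N$, define on $Z_N$
\[
\xi(x,y)=\pi(x)-\pi(y),\qquad\hat A(x,y)=\int_0^1DT\bigl(\pi(y)+\tau\xi(x,y)\bigr)\,\mathrm d\tau.
\]
Then $\xi\circ\sigma=\hat A\xi$, and $\hat A=A$ on the diagonal.

Fix $N_0$ so large that the cone fields of Lemma~\ref{l:dom} remain invariant for $\hat A$ on $Z_{N_0}$. Then $\hat A$ is uniformly hyperbolic, and $E^{ss}$ continues to an invariant field of subspaces $\hat E$. Let $P$ be the orthogonal projection onto $\hat E^\perp$, and let $\bar A$ be the quotient cocycle, so that $(P\circ\sigma)\hat A=\bar AP$. Domination means that
\begin{equation}\label{e:dom}
\|\hat A^t|_{\hat E}\|\,\|(\bar A^t)^{-1}\|\le Ce^{-ct}.
\end{equation}
Put $\Phi=P\xi$, so that $\Phi\circ\sigma=\bar A\Phi$.

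The forward orbit of a pair in $Z_{N_0}\cap X^2$ approaches the diagonal of $X$. Along it, vectors of $\hat E$ contract at a rate strictly faster than $-\chi_-$, while no nonzero vector of the quotient does. Thus, for distinct $x,y\in X$ with $(x,y)\in Z_{N_0}$,
\begin{equation}\label{e:strong}
\pi(x),\pi(y)\text{ form a strong stable pair}\iff\Phi(x,y)=0.
\end{equation}
Every strong stable pair in $K$ has a forward iterate of this form.

\begin{lemma}\label{l:rates}
For each $\ve>0$ there are $N$ and $C$ such that the following holds for $x,y\in X_N$ and $t\ge0$.
\begin{enumerate}
\item If $x_i=y_i$ for all $i\ge0$, then $|x(t)-y(t)|\le Ce^{-(\chi_--\ve)t}$.
\item If $x_i=y_i$ for all $i\le0$, then $|x(-t)-y(-t)|\le Ce^{-(\chi_+-\ve)t}$.
\item If $K$ has no strong stable pair, $x_i=y_i$ for all $i\ge0$, and $x_{-1}\ne y_{-1}$, then $|x(t)-y(t)|\ge C^{-1}e^{-(\chi_-+\ve)t}$.
\end{enumerate}
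\end{lemma}

\begin{proof}
On the diagonal of $X$, for some large $t_1$, the norm of $\hat A^{t_1}$ on its stable subspace is less than $e^{-(\chi_--\ve)t_1}$, and $\|(\bar A^{t_1})^{-1}\|<e^{(\chi_-+\ve)t_1}$. By continuity both bounds hold on $Z_N$ for large $N$. The chord $\xi$ tends to zero under iteration, so it lies in the stable subspace. This gives (1), and (2) is symmetric.

For (3), the pairs in $Z_{N_0}\cap X^2$ that differ at the index $-N_0-1$ form a compact set. By \eqref{e:strong}, $\Phi$ does not vanish on it. So $|\Phi|\ge c$ on the corresponding pairs in $X_N^2$ when $N$ is large. Now use $|\xi\circ\sigma^t|\ge|\bar A^t\Phi|$.
\end{proof}

\subsection{Transversality}
We use the following criterion. Let $\cO'\subseteq\Diff^2(M)$ be open, and let $Z$ be a compact metric space that can be covered by $e^{o(n)}$ sets of diameter $e^{-n}$. Call $\Theta\colon\cO'\times Z\to\R^d$ \emph{admissible} if $T\mapsto\Theta(T,\cdot)\in C^0(Z,\R^d)$ is $C^1$ and $\Theta(T,\cdot)$ is H\"older, locally uniformly in $T$. A zero $(T,z)$ of $\Theta$ is \emph{transversal} if $\partial_W\Theta(T,z)\ne0$ for some $C^2$ vector field $W$ along $T$.

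\begin{lemma}\label{l:trans}
For any countable family of admissible functions, the diffeomorphisms that occur in no transversal zero form a residual and prevalent subset of $\Diff^s(M)$.
\end{lemma}

\begin{proof}
Let $(V_j)$ be a dense sequence in $C^\infty(M,\R^D)$. Suppose that $(\Pi\circ G,z)$ is a transversal zero. Every $C^2$ field along $\Pi\circ G$ has the form $D\Pi(G)V$ with $V$ of class $C^2$. So some component of $\Theta(\Pi\circ G,z)$ has nonzero derivative in some direction $V_j$. This derivative is bounded away from zero on a product $\cW\times Z'$, where $\cW$ is a $C^2$ ball around $G$ and $Z'$ is a closed neighborhood of $z$.

The set $E$ of $G'\in\cW$ for which this component vanishes somewhere on $Z'$ is closed in $\cW$. On each line parallel to $V_j$, it is covered by $e^{o(n)}$ intervals of length $Ce^{-cn}$. So it meets each such line in a Lebesgue null set. By second countability, countably many sets $E$ cover all $G$ under consideration.

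By Fubini's theorem, every translate of their union is null for the law of $\sum_j\omega_j\ve_jV_j$, where $\ve_j>0$ decreases so fast that the series converges in $C^\infty$. This proves prevalence. Also, each $E\cap\Diff^s(M)$ is locally closed. It has empty interior, because $\Pi\circ(T+hV_j)\notin E$ for almost every small $h$. This proves residuality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:diffeo}]
Let $K=\pi(X)$ be a degenerate rigid set of $T$, with $X$ $\kappa$-rigid. We exhibit a transversal zero at $T$ of an admissible function. The function will be determined by the coding, $\kappa$, $N_0$, $X_{N_0}$, the dimensions of the bundles, and a basic neighborhood of $T$. Only countably many functions arise, so Lemma~\ref{l:trans} will finish the proof.

The cocycles $A$ and $\hat A$ depend in a $C^1$ way on $T\in\Diff^2(M)$, in the uniform norm. Dominated bundles are fixed points of graph transforms. They therefore depend in a $C^1$ way on the cocycle and are H\"older on the base. This gives the regularity required for admissibility in both cases below.

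When $T$ moves in the direction $W$, the variation $\dot x_t$ of $x(t)$ is the unique bounded solution of
\begin{equation}\label{e:var}
\dot x_{t+1}=DT(x(t))\,\dot x_t+W(x(t)).
\end{equation}
By hyperbolicity, $|\dot x_t|\le C\sum_ie^{-c|t-i|}|W(x(i))|$.

\smallskip
\emph{Case 1: $\chi_-=\chi_+$.} The splitting of Lemma~\ref{l:dom} persists on $X_{N_0}$ for $T'$ near $T$, if $N_0$ is large. For an invariant measure $\nu$ on $X_{N_0}$, set
\[
\Psi(T',\nu)=\int\left(\frac{\log|\det DT'|_{E^{ws}}|}{\dim E^{ws}}+\frac{\log|\det DT'|_{E^{wu}}|}{\dim E^{wu}}\right)\mathrm d\nu.
\]
Then $\Psi(T,\mu)=\chi_+-\chi_-=0$. Let $Z$ be the closure, in the Wasserstein metric, of the set of invariant measures of $\kappa$-rigid subshifts of $X_{N_0}$. Two such subshifts with the same $\cL_{\kappa n+1}$ give the same masses to words of length $n+1$. So Lemma~\ref{l:count} provides the covering property of $Z$.

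Partition $K$ into cylinders of diameter less than $\delta$, and choose a point $z_j$ in each. Let $W(z)=DT(z_j)(z-z_j)$ near the $j$th cylinder. On $K$ we have $|W|=O(\delta)$ and $DW=DT+O(\delta)$. By \eqref{e:var}, the variation of the cocycle $A$ over $X$ is $A+O(\delta)$. Multiplying the cocycle by $e^h$ adds $2h$ to $\Psi$. Hence $\partial_W\Psi=2+O(\delta)$, which is nonzero for small $\delta$.

\smallskip
\emph{Case 2: $K$ has a strong stable pair.} The function $\Phi$ is defined on $Z_{N_0}$ for all $T'$ near $T$. Let $Z$ be the closure of the set of pairs in $Z_{N_0}$ whose members belong to $\kappa$-rigid subshifts. It has the covering property by Lemma~\ref{l:count}. By \eqref{e:strong}, $\Phi(x,y)=0$ at $T$ for some distinct $x,y\in X$. After shifting, we may assume that their last disagreement is at an index $-N'$, with $N'$ as large as we wish.

Take a unit vector $e\in E^{ws}(\pi(x))$ and a large $\ell$. On $K$, let $W(\pi(z))=e$ if $z$ agrees with $\sigma^{-1}x$ on $[1-N',\ell]$, and let $W(\pi(z))=0$ otherwise. Then
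\[
W(x(-1))=e,\qquad W(y(-1))=0,\qquad W(x(t))=W(y(t))\quad\text{for }t\ge0.
\]
The sequence $x$ is not eventually periodic. So for each fixed $t\ne-1$, both $W(x(t))$ and $W(y(t))$ vanish when $\ell$ is large. By \eqref{e:var}, $\dot x_0\to e$ and $\dot y_0\to0$ as $\ell\to\infty$.

Let a subscript $t$ denote evaluation at $\sigma^t(x,y)$, and put $w_t=\dot x_t-\dot y_t$. For $t\ge0$, equation \eqref{e:var} gives
\[
w_{t+1}=\hat A_tw_t+O(|\xi_t|),
\]
uniformly in $\ell$ and $N'$. Differentiating $\Phi_t=\bar A^t\Phi_0$ at the zero gives
\[
\partial_W\Phi_0=(\bar A^t)^{-1}\bigl(P_tw_t+(\partial_WP_t)\xi_t\bigr).
\]
Since $\xi_0\in\hat E$, inequality \eqref{e:dom} gives $\|(\bar A^t)^{-1}\||\xi_t|\le Ce^{-ct}|\xi_0|$. Also $\partial_WP_t$ is bounded in $t$. Letting $t\to\infty$ and summing the errors, we obtain
\[
\partial_W\Phi_0=P_0w_0+O(|\xi_0|).
\]
As $N'\to\infty$, we have $|\xi_0|\to0$, while $|P_0e|$ stays bounded below. So $\partial_W\Phi_0\ne0$ if first $N'$ and then $\ell$ are taken large.

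A strong unstable pair is treated by the same argument with time reversed.
\end{proof}

\section{Random perturbations of the potential}\label{s:random}

Fix $T$, $\Lambda$, $r$ and $f_0$ as in Theorem~\ref{t:brick}, and let $f=f_0+\sum_j\omega_ja_jg_j$.

\begin{lemma}\label{l:stable}
Almost surely there is $C$ such that, for every maximizing measure $\mu$ and every invariant probability measure $\nu$ on $\Lambda$,
\[
\|\nu-\mu\|_R\le C\bigl(\beta(f)-\nu(f)\bigr)^{1/2}.
\]
In particular, the maximizing measure is unique.
\end{lemma}

\begin{proof}
Put
\[
S_j=\sup_{h>0}\,h^{-2}\bigl(\beta(f+hg_j)+\beta(f-hg_j)-2\beta(f)\bigr).
\]
On a line in the direction $g_j$, the function $\beta$ is convex and $1$-Lipschitz. Its second derivative is a measure of mass at most $2$, and $S_j$ is at most twice the Hardy--Littlewood maximal function of that measure. The weak type inequality gives $\P(S_j>\lambda)\le C/(a_j\lambda)$. Since $\sum a_j<\infty$, the Borel--Cantelli lemma shows that almost surely $S_j\le Ca_j^{-2}$ for all $j$, with a random constant $C$.

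Let $\delta=\beta(f)-\nu(f)$. Test one of $f\pm hg_j$ against $\nu$ and the other against $\mu$. This gives $h|\nu(g_j)-\mu(g_j)|-\delta\le S_jh^2$. Optimizing in $h$ yields $|\nu(g_j)-\mu(g_j)|\le Ca_j^{-1}\delta^{1/2}$. Now apply \eqref{e:fourier}.
\end{proof}

\begin{prop}\label{p:rigid}
Almost surely, either $f$ is locked or the support $K$ of its maximizing measure $\mu$ is a rigid set.
\end{prop}

\begin{proof}
Fix a periodic orbit $O$. On each line parallel to $\psi_O$, Lemma~\ref{l:lock} shows that at most one potential is maximized by $\mu_O$ without being locked. There are countably many $O$, and each $\psi_O$ is one of the $g_j$. By Fubini's theorem, almost surely $f$ is locked if $K$ is finite. So assume that $K$ is infinite and that the conclusion of Lemma~\ref{l:stable} holds.

The function $F$ in \eqref{e:F} vanishes on $K$. Every invariant measure on $K$ is therefore maximizing, so $K$ is uniquely ergodic and minimal. Since $F$ is Lipschitz, Lemma~\ref{l:stable} gives
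\begin{equation}\label{e:near}
\|\nu-\mu\|_R\le C\ve^{1/2}\quad\text{if $\supp\nu$ lies within distance $\ve$ of $K$.}
\end{equation}

\emph{Step 1: $K$ has zero entropy and is totally disconnected.} Fix $k$. For small $\ve$, take a periodic orbit $O$ within $\ve$ of $K$ and of period at most $\ve^{-1/k}$. Put $\rho=\ve^{1/(4R)}$. There is a smooth function with values in $[0,1]$ that equals $1$ on $O$, is supported within $\rho$ of $O$, and has $C^R$ norm at most $C\rho^{-R}$. By \eqref{e:near}, the $\rho$-neighborhood of $O$ has $\mu$-measure at least $1/2$. This neighborhood is a union of at most $\rho^{-4R/k}$ balls of radius $\rho$. Since $T$ is Lipschitz, Katok's entropy formula \cite{Ka80} bounds the entropy of $\mu$ by $C/k$, with $C$ independent of $k$. So $\mu$ has zero entropy, and hence so does $T|_K$.

Thus $K$ is covered by $e^{o(n)}$ dynamical balls for the time interval $[-n,n]$. By hyperbolicity these have diameter at most $Ce^{-cn}$. So $K$ has box dimension zero and is totally disconnected. Hence $K=\pi(X)$ in some coding, and $|\cL_n(X)|=e^{o(n)}$.

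\smallskip
\emph{Step 2: $X$ is rigid.} For large $n$, the set $\pi(X_{\kappa n})$ lies in $\Lambda$ and within $Ce^{-c\kappa n}$ of $K$. By \eqref{e:near} and Lemma~\ref{l:bump}, we can fix $\kappa$ so that
\[
|\nu[w]-\mu[w]|\le e^{-n}
\]
for all large $n$, all invariant $\nu$ on $X_{\kappa n}$, and all words $w$ of length $n+1$. The frequencies of $w$ in two simple cycles of $\Gamma_{\kappa n}$ are rational numbers with denominators $e^{o(n)}$. They differ by at most $2e^{-n}$, so they are equal for large $n$. The arc masses of any invariant measure on $X_{\kappa n}$ are a convex combination of those of simple cycles. This proves the rigidity condition for $n\ge n_0$. Replacing $\kappa$ by $\kappa n_0$ gives it for all $n$.
\end{proof}

We need one more almost sure property. Fix a coding, $\kappa$, and $k\ge2$. Let $x^i$, $i\in\Z/k\Z$, be points of a $\kappa$-rigid subshift of $\Sigma$ that agree on $[0,n)$, where $n$ is large. Let $z^i=[x^{i+1},x^i]$ be the splice along $[0,n)$, and define
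\begin{equation}\label{e:Xi}
\Xi_t(g)=\sum_i\bigl(g(x^i(t))-g(z^i(t))\bigr),\qquad\Xi(g)=\sum_{t\in\Z}\Xi_t(g).
\end{equation}
The sequence $z^i$ has the future of $x^i$ and the past of $x^{i+1}$. So the series converges exponentially for Lipschitz $g$, and $\Xi$ vanishes on constants and on Lipschitz coboundaries.

\begin{lemma}\label{l:dioph}
Almost surely the following holds for every coding and all $\kappa$, $k$, $\ve>0$ and $H>0$. For all large $n$, every functional \eqref{e:Xi} satisfies
\[
|\Xi(f)|\ge ce^{-\ve n}\|\Xi\|_R-Ce^{-Hn}.
\]
\end{lemma}

\begin{proof}
It suffices to treat countably many choices of the data, so we fix one. There is a constant $H'$ such that two tuples agreeing on $[-H'n,H'n]$ give functionals with
\[
|\Xi(g)-\Xi'(g)|\le e^{-Hn}\|g\|_{C^1}
\]
for large $n$. Indeed, the terms with $|t|\le H'n/2$ are exponentially close, and the remaining terms are exponentially small. By Lemma~\ref{l:count} there are $e^{o(n)}$ restrictions of tuples to this interval. Choose one representative $\Xi'$ for each.

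By \eqref{e:fourier}, there is $j$ with $a_j|\Xi'(g_j)|\ge c\|\Xi'\|_R$. Conditioning on all coefficients except $\omega_j$ gives
\[
\P\bigl(|\Xi'(f)|<ce^{-\ve n}\|\Xi'\|_R\bigr)\le e^{-\ve n}.
\]
A union bound and the Borel--Cantelli lemma finish the proof.
\end{proof}

\section{Proof of Theorem~\ref{t:brick}}\label{s:proof}

Take $f$ satisfying Lemma~\ref{l:stable} and Proposition~\ref{p:rigid}, and satisfying Lemma~\ref{l:dioph} for both $T$ and $T^{-1}$. Suppose, for a contradiction, that the support $K=\pi(X)$ of its maximizing measure is a non-degenerate rigid set, with $X$ $\kappa$-rigid. Reversing time preserves rigidity and maximizing measures, so we may assume that
\[
\chi\coloneqq\chi_-<\chi_+.
\]

For $x,y\in X_N$ that agree on $[0,n)$, with $n\ge N$, put
\[
\Box_tg=g(x(t))+g(y(t))-g([x,y](t))-g([y,x](t)).
\]

\begin{lemma}\label{l:box}
There is $c_0\in(0,\chi/2)$ with the following property. For each $\ve\in(0,\chi/2)$ there are $N$ and $C$ such that, for all $x,y$ as above and all $t\in\Z$,
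\[
|\Box_tg|\le C\|g\|_{C^2}\,e^{-(\chi-\ve)n-c_0|t-n|}.
\]
\end{lemma}

\begin{proof}
Take $N\ge N_0$ from Lemma~\ref{l:rates}. Set
\begin{align*}
\xi_t&=x(t)-[y,x](t),&\xi'_t&=[x,y](t)-y(t)&&(t\ge0),\\
\eta_t&=x(t)-[x,y](t),&\eta'_t&=[y,x](t)-y(t)&&(t<n).
\end{align*}
Then $|\xi_t|+|\xi'_t|\le Ce^{-(\chi-\ve)t}$ and $|\eta_t|+|\eta'_t|\le Ce^{-(\chi_+-\ve)(n-t)}$. The second bound gives the lemma for $t<N_0$, and the first gives it for $t\ge n-N_0$, provided that $c_0<\chi_+-\chi$.

For the remaining times, consider $e_t=\xi_t-\xi'_t=\eta_t-\eta'_t$. We have $\xi_{t+1}=\hat A_t\xi_t$ and $\xi'_{t+1}=\hat A'_t\xi'_t$, where $\hat A_t$ and $\hat A'_t$ are the averages of $DT$ over the two chords. These averages differ by $O(|\eta_t|+|\eta'_t|)$. So
\[
e_{t+1}=\hat A_te_t+O(b_t),\qquad b_t\coloneqq|\xi'_t|(|\eta_t|+|\eta'_t|)\le Ce^{-(\chi-\ve)n-(\chi_+-\chi)(n-t)}.
\]
The sequence $\hat A_t$ is uniformly hyperbolic, with a rate $\theta<1$ that does not depend on $\ve$. Estimating the stable component forward and the unstable component backward gives
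\[
|e_t|\le C\Bigl(\theta^t|e_{N_0}|+\theta^{n-t}|e_{n-N_0}|+\sum_i\theta^{|t-i|}b_i\Bigr).
\]
Here $|e_{N_0}|\le Ce^{-(\chi_+-\ve)n}$ and $|e_{n-N_0}|\le Ce^{-(\chi-\ve)n}$. If also $c_0<\log(1/\theta)$, we obtain $|e_t|\le Ce^{-(\chi-\ve)n-c_0(n-t)}$. The same computation with $g$ in place of $T$ gives $|\Box_tg|\le C\|g\|_{C^2}(|e_t|+b_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:brick}]
We fix the constants in the following order. Let $C_R$ be as in Lemma~\ref{l:bump}. Choose an integer $B>\kappa$ with $c_0B/\kappa\ge\chi+4$, and put $B'=\chi+3+C_R(B+1)$. Choose an integer $Q$ with
\[
Q\ge2B,\qquad(\chi_+-\chi)Q\ge(\chi_++c_0)B,\qquad\chi Q/2\ge B'+4.
\]
Let $\delta$ be given by Proposition~\ref{p:ring}, and fix $0<\ve<\min\{\delta,\chi/2,1\}$. Take $N$ so large that Lemmas~\ref{l:rates} and~\ref{l:box} apply and $\pi(X_N)\subseteq\Lambda$. Finally, take an $(n,m,Q)$-ring of size $k\le b$ from Proposition~\ref{p:ring}, with $n$ large. Note that $\ve n\le m\le n/Q$.

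Choose $x^i,y^i\in X$ that read $p_iwq_i$ and $p_{i+1}wq_i$, respectively, on $[-Qm,n+Qm)$. Let $z^i$ and $\Xi$ be defined from the $x^i$ as in \eqref{e:Xi}.

\smallskip
\emph{Step 1: $\Xi(f)$ is small.} For $x\in X_N$, put $\mathcal D(x)=\sum_{t\in\Z}F(x(t))\ge0$, with $F$ from \eqref{e:F}. Then $\mathcal D=0$ on $X$. Suppose that $x,y\in X_N$ have finite $\mathcal D$ and agree on an interval of length $n'\ge N$. The constant and the coboundary in $F$ cancel in $\sum_t\Box_tF$, so Lemma~\ref{l:box} gives
\[
\mathcal D([x,y])+\mathcal D([y,x])\le\mathcal D(x)+\mathcal D(y)+Ce^{-(\chi-\ve)n'}.
\]
Now $z^i=[[x^{i+1},y^i],x^i]$, where the first splice is along $p_{i+1}w$ and the second along $wq_i$. Both words have length $n+Qm$. Since $\Xi(f)=-\Xi(F)=\sum_i\mathcal D(z^i)$, we get
\begin{equation}\label{e:upper}
0\le\Xi(f)\le Ce^{-(\chi-\ve)(n+Qm)}\le Ce^{-\chi n-(B'+3)m}.
\end{equation}

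\emph{Step 2: $\|\Xi\|_R$ is large.} The sequences $x^1$ and $z^1$ agree on $[0,\infty)$ and differ somewhere in $[-m,0)$. By Lemma~\ref{l:rates}(3),
\begin{equation}\label{e:main}
|x^1(n)-z^1(n)|\ge ce^{-(\chi+\ve)(n+m)}\ge ce^{-\chi n-(\chi+2)m}.
\end{equation}
Let $\phi$ be a smooth function, with $C^R$ norm at most $C$, that is affine on $U_{x^1_n}$ with unit gradient in the direction of $x^1(n)-z^1(n)$. Put $\ell=Bm$, and let $v$ be the restriction of $x^1$ to $[n-\ell,n+m)$. Let $g$ be the product of $\phi$ and the function given by Lemma~\ref{l:bump} for the cylinder of $v$ on $[-\ell,m)$. Then
\[
\|g\|_{C^R}\le Ce^{C_R(B+1)m}.
\]
For $z\in\Sigma$, we have $g(z(t))=\phi(z(t))$ if $z$ reads $v$ on $[t-\ell,t+m)$, and $g(z(t))=0$ otherwise. In the first case we say that $z$ is \emph{active} at time $t$. Recall that two occurrences in $X$ of a word of length at least $\ell$ are at least $\ell/\kappa>m$ apart. We distinguish three ranges of $t$.

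\smallskip
(a) \emph{$t<\ell$.} The sequences $x^{i+1}$ and $z^i$ agree on $(-\infty,n)$, so they are active at the same times in this range. By Lemma~\ref{l:rates}(2), these times contribute at most $Ce^{-(\chi_+-\ve)(n-\ell)}$ to $|\Xi(g)|$. By the choice of $Q$, this is at most $Ce^{-(\chi-\ve)n-c_0\ell/\kappa}$.

\smallskip
(b) \emph{$\ell\le t\le n-m$.} Activity depends only on $w$, so either $\Xi_t(g)=0$ or $\Xi_t(g)=\Xi_t(\phi)$. In the second case $x^1$ is active at both $t$ and $n$, so $n-t\ge\ell/\kappa$. Moreover, $\Xi_t(\phi)$ is the sum over $i$ of the expressions $\Box_t\phi$ for the pairs $x^i$ and $[x^{i+1},x^1]$. Indeed, the additional terms, which involve the points $[x^i,x^1]$, cancel cyclically. By Lemma~\ref{l:box}, these times contribute at most $Ce^{-(\chi-\ve)n-c_0\ell/\kappa}$.

\smallskip
(c) \emph{$t>n-m$.} The sequences $x^i$ and $z^i$ are active at the same times in this range. At $t=n$ they are active only for $i=1$, since the prefixes of length $m$ of the $q_i$ are distinct. So $\Xi_n(g)=|x^1(n)-z^1(n)|$. If $x^i$ is active at $t\ne n$, the first $\ell$ letters of $v$ occur in $x^i$ at both $n-\ell$ and $t-\ell$. Hence $t\ge n+\ell/\kappa$. By Lemma~\ref{l:rates}(1), the times $t\ne n$ contribute at most $Ce^{-(\chi-\ve)(n+\ell/\kappa)}$.

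\smallskip
Altogether, by the choice of $B$,
\[
|\Xi(g)-\Xi_n(g)|\le Ce^{-(\chi-\ve)n-c_0\ell/\kappa}\le Ce^{-\chi n-(\chi+3)m}.
\]
For large $n$ this is negligible compared with \eqref{e:main}. Dividing by $\|g\|_{C^R}$, we conclude that
\[
\|\Xi\|_R\ge e^{-\chi n-B'm}.
\]

\emph{Step 3: the contradiction.} Apply Lemma~\ref{l:dioph} with $H=\chi+B'+2$. For large $n$ it gives
\[
|\Xi(f)|\ge ce^{-\chi n-(B'+1)m}.
\]
Since $m\to\infty$ with $n$, this contradicts \eqref{e:upper}. Therefore, almost surely, $f$ is locked or $K$ is a degenerate rigid set.
\end{proof}

Non-degeneracy was used only in this last section. The gap between $\chi_-$ and $\chi_+$ makes one end of a ring dominate, and the absence of strong pairs gives \eqref{e:main}. The remaining question for every Axiom~A diffeomorphism is whether a degenerate rigid set can carry the maximizing measure for a non-shy set of smooth potentials.

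\end{document}
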